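# The first-order line of the 3-dimensional $n$-component $|\varphi|^6$ model and its tricritical endpoint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weakly coupled $n$-component $|\varphi|^6$ model on $\mathbb Z^3$ has, for every $n\ge1$, a curve of first-order phase transitions which ends at the tricritical point constructed by Bauerschmidt, Lohmann and Slade. Near the endpoint, the jump in the density vanishes linearly, with a logarithmic correction of exponent $\frac{n+14}{3n+22}$. We also construct first-order transitions in nonzero field, the tricritical wings. The proof follows a renormalisation group flow away from its stable manifold, and stops it while it is still perturbative. The remaining scales are integrated by entropy estimates, and the infrared bound converts the resulting approximate Landau theory into exact discontinuities.

## 1 Introduction and main results

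Landau theory predicts that a spin system with a triple-well potential has a line of first-order transitions, along which the discontinuities shrink until they disappear at a tricritical point. The upper critical dimension for this phenomenon is 3. Bauerschmidt, Lohmann and Slade [BLS] identified the tricritical point of the $|\varphi|^6$ model on $\mathbb Z^3$ through the decay of its two-point function, and conjectured that a first-order line ends there. In this paper we construct that line.

### 1.1 The $|\varphi|^6$ model

Fix $n\ge1$ and a large even integer $L$, and let $\Lambda=\mathbb Z^3/L^N\mathbb Z^3$. For $\varphi:\Lambda\to\mathbb R^n$, let $\tau_x=\frac12|\varphi_x|^2$. Given $a>0$, $g,\nu\in\mathbb R$ and $h\ge0$, the Hamiltonian is

$$H(\varphi)=\tfrac12(\varphi,-\Delta\varphi)+\sum_{x\in\Lambda}\big(a\tau_x^3+g\tau_x^2+\nu\tau_x-h\varphi^1_x\big),\tag{1.1}$$

where $\Delta$ is the nearest-neighbour Laplacian. The *pressure*

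$$p(g,\nu,h)=\lim_{N\to\infty}|\Lambda|^{-1}\log\int e^{-H(\varphi)}d\varphi$$

exists [LP] and is convex. The *magnetisation*, the *spontaneous magnetisation* and the *density jump* are

$$M(g,\nu,h)=\partial_h^+p,\qquad M(g,\nu)=M(g,\nu,0),\qquad \delta\rho(g,\nu)=(\partial_\nu^+-\partial_\nu^-)p(g,\nu,0).$$

Thus $\delta\rho$ is the discontinuity in the mean of $\tau_x$, and it plays the role of the latent heat.

For small $a$, we write $(g_c,\nu_c)=O(a)$ for the point constructed in [BLS], where the two-point function decays like $|x|^{-1}$. We recall its definition in Theorem 3.1(iv).

### 1.2 Main results

Let

$$\gamma=\frac{2(n+4)}{3n+22},\qquad\text{so that}\qquad 1-\gamma=\frac{n+14}{3n+22}.$$

**Theorem 1.1.** *Let $n\ge1$ and let $a>0$ be sufficiently small. There is a continuous function $\nu^*:(-\infty,g_c]\to\mathbb R$, with $\nu^*(g_c)=\nu_c$, which has the following properties.*

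*(i) For every $g<g_c$, with $\nu^*=\nu^*(g)$,*

$$\delta\rho(g,\nu^*)>0,\qquad M(g,\nu^*)>0,\qquad \limsup_{\nu\downarrow\nu^*}M(g,\nu)\le\tfrac12M(g,\nu^*).$$

*(ii) At the endpoint, $\delta\rho(g_c,\nu_c)=M(g_c,\nu_c)=0$.*

*(iii) There are $B_1,B_2>0$ such that, as $s=g-g_c\uparrow0$,*

$$\delta\rho(g,\nu^*)\sim B_1|s|(\log|s|^{-1})^{1-\gamma},\qquad M(g,\nu^*)^2\sim B_2|s|(\log|s|^{-1})^{1-\gamma},\tag{1.2}$$

*and $\limsup_{\nu\downarrow\nu^*}M(g,\nu)=o(M(g,\nu^*))$.*

The proof also describes a full neighbourhood of the endpoint, to leading order.

**Theorem 1.2.** *For $n,a$ as above, there are constants $A_2,A_4,A_6>0$ and a continuous function $\nu_\circ$, differentiable at $g_c$ and with $\nu_\circ(g_c)=\nu_c$, such that the following holds. Let $s=g-g_c$, $t=\nu-\nu_\circ(g)$, $\ell=-\log(|s|+|t|^{1/2}+h^{2/5})$, and*

$$F(m)=A_6\ell^{-1}m^6+A_4\ell^{-\gamma}s\,m^4+A_2t\,m^2-hm,\qquad m_0=(|s|\ell^{1-\gamma})^{1/2}+(|t|\ell)^{1/4}+(h\ell)^{1/5}.$$

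*Then, as $(s,t,h)\to0$,*

$$F(M(g,\nu,h))=\min F+o(m_0^6/\ell).$$

*Moreover, $A_6=\frac{\pi^2}{3(3n+22)}(1+O(a))$.*

In particular, as $t\downarrow0$ and $h\downarrow0$ respectively,

$$M(g_c,\nu_c-t)\sim\Big(\frac{A_2\,t\log t^{-1}}{6A_6}\Big)^{1/4},\qquad M(g_c,\nu_c,h)\sim\Big(\frac{h\log h^{-1}}{15A_6}\Big)^{1/5}.$$

**Theorem 1.3.** *Fix $b\in(\frac14,\frac35)$. For $s<0$, let $t=bA_4^2(A_2A_6)^{-1}s^2(\log|s|^{-1})^{1-2\gamma}$. If $|s|$ is sufficiently small, then $h\mapsto M(g,\nu_\circ(g)+t,h)$ is discontinuous at some $h>0$. As $s\uparrow0$, the jump is asymptotic to a positive multiple of $|s|^{1/2}(\log|s|^{-1})^{(1-\gamma)/2}$.*

### 1.3 Discussion

The phase diagram consisting of a first-order line and two wings was proposed by Griffiths [Gr] for helium mixtures, which correspond to $n=2$. The logarithmic corrections were predicted in [WR, SAS]. For $n=1$ and $n=2$, the exponent in (1.2) is $\frac35$ and $\frac47$.

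Tricritical phase diagrams have been determined rigorously for mean-field models [EMO, BSl]. On $\mathbb Z^d$, Gunaratnam, Krachun and Panagiotis [GKP] proved that the transition of the Blume–Capel model is discontinuous in one parameter range and continuous in another. Their argument does not describe the region between the two. The closest work to ours is [BLS]. It gives the two-point function at $(g_c,\nu_c)$, but leaves open whether any first-order transition occurs near that point, and its method does not reach the ordered phase.

Theorem 1.1 establishes the first-order half of the diagram conjectured in [BLS, Section 1.5.1], for all $n\ge1$. We do not prove that the transition is continuous for $g>g_c$. There, Theorem 1.2 shows only that any discontinuity of $M$ is $o(m_0)$. We also do not prove that $M(g,\nu)$ is exactly zero just above $\nu^*(g)$.

Our starting point is the method of Bauerschmidt, Brydges and Slade [BBS1] for the 4-dimensional weakly self-avoiding walk. They tune a renormalisation group flow to its stable manifold, and read off the power of the logarithm from the growth of an infinitesimal displacement. Here there are two unstable directions. We make finite displacements in both, and follow them until they are comparable with the sextic coupling constant. At that scale the effective potential is a Landau polynomial which can have several wells.

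The idea of stopping a near-critical flow and treating the remaining scales separately appears in [HT]. It also appears in Lohmann's proof [Lo] of the logarithmic correction to the critical isotherm of the $\varphi^4_4$ model. Lohmann uses a cluster expansion about a single massive minimum, and remarks that the large-field bounds of [BS4, BS5] are too weak for his argument. We have coexisting minima, Goldstone modes when $n\ge2$, and only those weak bounds. Proposition 5.1 overcomes this by estimating the free energy through relative entropy.

The use of the infrared bound to force a discontinuity is due to Biskup and Chayes [BC], who work in high dimensions. Here the small parameter is supplied by infrared asymptotic freedom instead.

### 1.4 Organisation

In Section 2, we reduce Theorems 1.1–1.3 to an approximate Landau theory, Theorem 2.1. In Section 3, we state the results we need about the renormalisation group map. In Section 4, we study flows near the tricritical one. In Section 5, we integrate the scales beyond the one where the flow is stopped. In Section 6, we prove Theorem 2.1. Appendix A treats large negative $g$.

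Constants $C,c$, and those in $O(\cdot)$, may depend on $n$, $L$ and other fixed parameters. They do not depend on $a$, on $N$, or on the scale $j$.

## 2 Reformulation in renormalised parameters

### 2.1 Approximation by Landau theory

Let $z_0=O(a)$ be the field strength renormalisation of Theorem 3.1(iv), and let $a_0=a(1+z_0)^3$. We replace $\varphi$ by $(1+z_0)^{1/2}\varphi$. This adds a constant to $p$, and multiplies $g,\nu,h,M,\delta\rho$ by fixed powers of $1+z_0$. It therefore suffices to prove the theorems for the rescaled model, and we keep the same names for the rescaled quantities. With $\tau_{\Delta,x}=\frac12\varphi_x\cdot(-\Delta\varphi)_x$ and $V(X)=\sum_{x\in X}V_x$, we now have

$$H=\tfrac12(\varphi,-\Delta\varphi)+V_0(\Lambda)-h\sum_x\varphi_x^1,\qquad V_0=a_0\tau^3+g\tau^2+\nu\tau+z_0\tau_\Delta.\tag{2.1}$$

We call a sequence $\epsilon_j\ge0$, depending on $a$, *negligible* if $\epsilon_j\to0$ as $j\to\infty$ for each small $a$, and $\sup_j\epsilon_j\to0$ as $a\downarrow0$. The symbol $\epsilon_j$ may denote different negligible sequences in different places.

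**Theorem 2.1.** *There is $\eta\in(0,1)$ such that, for every $\Theta\ge1$ and for $a$ sufficiently small depending on $\Theta$, there exist:*

- *constants $c_g,c_\nu=1+O(a)$;*
- *a continuous function $\nu_\circ(g)=O(a+|g|)$, differentiable at $g_c$, with $\nu_\circ(g_c)=\nu_c$;*
- *a positive sequence $\alpha_j$ with*

$$\alpha_0=a_0,\qquad\frac{\alpha_{j+1}}{\alpha_j}=1+O(a),\qquad\alpha_j\sim\frac{\mathsf b}{j\log L},\qquad\mathsf b=\frac{8\pi^2}{3(3n+22)};\tag{2.2}$$

*for which the following holds. With $s=g-g_c$ and $t=\nu-\nu_\circ(g)$, let*

$$y_2=\frac{c_gL^j(\alpha_j/\alpha_0)^\gamma s}{\alpha_j},\qquad y_1=\frac{c_\nu L^{2j}t}{\alpha_j},\qquad y_0=\frac{L^{5j/2}h}{\alpha_j},\tag{2.3}$$

$$U(m)=\tfrac18m^6+\tfrac14y_2m^4+\tfrac12y_1m^2-y_0m.$$

*Suppose that $\max_i|y_i|\le\eta$, or that $j=0$ and $\max_i|y_i|\le\Theta$. Then $m=L^{j/2}M(g,\nu,h)$ obeys*

$$U(m)\le\min U+\epsilon_j.\tag{2.4}$$

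*In addition, $p(g,\cdot,h)$ has a subgradient $-\rho$ at $\nu$ such that*

$$\big|c_\nu^{-1}L^j\rho-\tfrac12m^2-k_j(g)\big|\le\epsilon_j,\tag{2.5}$$

*where $k_j(g)$ does not depend on $\nu$ or $h$.*

### 2.2 Proof of Theorem 1.1 assuming Theorem 2.1

The next lemma turns (2.4)–(2.5) into a discontinuity. Let $P_y(\tau)=\tau^3-2\tau^2+y\tau$.

**Lemma 2.2.** *Let $\Phi:\mathbb R\to\mathbb R$ be concave, and let $\tau:[0,2]\to[0,\infty)$ be upper semicontinuous. Suppose that for each $y\in[0,2]$, $\Phi$ has a supergradient $r(y)$ at $y$ with*

$$P_y(\tau(y))\le\min_{[0,\infty)}P_y+\epsilon,\qquad|r(y)-\tau(y)|\le\epsilon.$$

*Then, with $o(1)$ referring to $\epsilon\to0$, there is $y^*=1+o(1)$ such that $\tau(y^*)=1+o(1)$ and $\sup_{y>y^*}\tau(y)=o(1)$. The derivative of $\Phi$ jumps by $1+o(1)$ at $y^*$, and by $o(1)$ at all other points of $(0,2)$.*

*Proof.* The minimisers of $P_y$ are $0$ for $y\ge1$, and $\tau_y=\frac13(2+\sqrt{4-3y})\ge1$ for $y\le1$. By compactness, uniformly in $y$, the point $(y,\tau(y))$ is within $o(1)$ of one of the two arcs

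$$\{(y',0):1\le y'\le2\},\qquad\{(y',\tau_{y'}):0\le y'\le1\}.$$

Since $r$ is non-increasing, $\tau(y)\ge\tau(y')-2\epsilon$ for $y<y'$. The set of $y$ for which the second arc is the nearby one is therefore an initial interval. It is closed, by upper semicontinuity, and its endpoint $y^*$ is $1+o(1)$. The claims follow, because $\tau_1=1$ and the one-sided derivatives of $\Phi$ are the one-sided limits of $r$. ∎

*Proof of Theorem 1.1.* Let $h=0$. The function $M(g,\cdot)$ is upper semicontinuous, since it is the infimum over $h>0$ of the continuous functions $h^{-1}(p(g,\cdot,h)-p(g,\cdot,0))$. Similarly, $\delta\rho$ is upper semicontinuous in $(g,\nu)$.

(i) For $g=-2a_0\theta$ and $\theta\ge\theta_1$, with $\theta_1$ a large constant, Lemma A.1 verifies the hypotheses of Lemma 2.2. This gives (i) for these $g$.

Choose $\theta_2\ge1$ so that $|y_2|\le\theta_2$ at $j=0$ whenever $-4a_0\theta_1\le g<g_c$, and let $\Theta=\theta_2^2$. Call $j$ *usable* for $g<g_c$ if $\eta/(4L)\le|y_2|\le\eta$, or if $j=0$ and $\eta/(4L)\le|y_2|\le\theta_2$. When $j$ increases by one, $y_2$ is multiplied by $L(1+O(a))$. Hence the closed intervals of $g$ on which $j=0,1,2,\ldots$ is usable overlap consecutively, and they cover $[-4a_0\theta_1,g_c)$.

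For usable $j$, set

$$y=4y_1/y_2^2,\qquad\tau(y)=m^2/|y_2|,\qquad\text{so that}\qquad U(m)=(|y_2|/2)^3P_y(\tau(y)).$$

Theorem 2.1 applies for all $y\in[0,2]$. It verifies the hypotheses of Lemma 2.2, with $\epsilon=O(\epsilon_j)$ and

$$\Phi(y)=-(2/|y_2|)^3\alpha_j^{-1}L^{3j}p(g,\nu,0)-2k_j(g)y/|y_2|.$$

Let $\nu^*(g)$ be the value of $\nu$ corresponding to $y^*$. Then (i) holds for small $a$.

We check that $\nu^*$ is well defined and continuous. The point $y^*$ is the only point of $(0,2)$ at which $\Phi'$ jumps by more than $\frac12$. If both $j$ and $j+1$ are usable, the two definitions of $y$, and the two normalisations of the jump, agree up to factors $1+O(a)$. They therefore select the same $\nu^*$. For $\theta\in[\theta_1,2\theta_1]$, the definitions at $j=0$ and in Lemma A.1 agree up to errors $O(\theta_1^{-1}+a)$, and again they select the same point. On each interval, the uniqueness of the large jump and the upper semicontinuity of $\delta\rho$ show that $\nu^*$ has a closed graph. Since $\nu^*$ is locally bounded, it is continuous.

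(iii) As $s\uparrow0$, a usable $j$ satisfies $j\log L\sim\log|s|^{-1}$, by (2.2)–(2.3). In particular $\epsilon_j\to0$, and Lemma 2.2 gives

$$M(g,\nu^*)^2\sim L^{-j}|y_2|,\qquad\delta\rho(g,\nu^*)\sim\tfrac12c_\nu L^{-j}|y_2|,\qquad L^{-j}|y_2|=c_g\alpha_0^{-\gamma}\alpha_j^{\gamma-1}|s|.$$

With (2.2), this proves (1.2). The last claim of (iii) is also part of Lemma 2.2. Since $\nu^*-\nu_\circ=O(\alpha_jL^{-2j})$, we have $\nu^*(g)\to\nu_c$.

(ii) For $s=t=0$, (2.4) shows that $L^{j/2}M$ is bounded in $j$, so $M=0$. By (2.4)–(2.5) at $s=0$ and $y_1=\pm\eta$, and by convexity, $\delta\rho(g_c,\nu_c)=O(L^{-j})$ for every $j$. ∎

### 2.3 Proof of Theorems 1.2–1.3 assuming Theorem 2.1

*Proof of Theorem 1.2.* Let $j$ be the largest scale with $\max_i|y_i|\le\eta$. As $(s,t,h)\to0$, we have $j\log L\sim\ell$, and $L^{-j/2}$ is comparable with $m_0$. By (2.3),

$$\alpha_jL^{-3j}U(L^{j/2}m)=\tfrac18\alpha_jm^6+\tfrac14c_g(\alpha_j/\alpha_0)^\gamma s\,m^4+\tfrac12c_\nu t\,m^2-hm.$$

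Let $A_6=\mathsf b/8$, $A_4=\frac14c_g(\mathsf b/\alpha_0)^\gamma$ and $A_2=\frac12c_\nu$. By (2.2), the right-hand side is $F(m)+o(m_0^6/\ell)$, uniformly for $m=O(m_0)$. The minimisers of both polynomials are $O(m_0)$, and so is $M$, by (2.4). The theorem now follows from (2.4). ∎

*Proof of Theorem 1.3.* Let $\ell_s=\log|s|^{-1}$ and $m_1^2=A_4|s|\ell_s^{1-\gamma}/A_6$, and write $h=\hat hA_6m_1^5/\ell_s$. Let $f(x)=x^6-x^4+bx^2$. By Theorem 1.2, $M/m_1$ minimises $f(x)-\hat hx$ up to $o(1)$, uniformly for bounded $\hat h\ge0$.

Since $b>\frac14$, the only minimiser of $f$ is $0$. Since $b<\frac35$, $f''$ changes sign exactly twice on $(0,\infty)$. There is therefore one value $\hat h^*>0$ for which $f(x)-\hat h^*x$ has two minimisers $x_-<x_+$. The minimiser lies below $x_-$ for smaller $\hat h$, and above $x_+$ for larger $\hat h$. Hence the non-decreasing function $M/m_1$ passes from below $x_-+o(1)$ to above $x_+-o(1)$ without taking a value in between. It has a jump of size $x_+-x_-+o(1)$, located at $\hat h=\hat h^*+o(1)$. ∎

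## 3 Renormalisation group map

In this section, we state the results that we take from [BLS], and then put the map in triangular form. We use only the massless case, without observable fields.

### 3.1 Covariance decomposition

By [Ba] and [BLS, Appendix A], $(-\Delta_{\mathbb Z^3})^{-1}=\sum_{j\ge1}C_j$. The $C_j$ are translation invariant and positive semi-definite, and for every multi-index $\beta$,

$$C_j(x)=0\quad(|x|\ge\tfrac12L^j),\qquad|\nabla^\beta C_j(x)|\le C_\beta L^{-j(1+|\beta|)}.\tag{3.1}$$

Let $w_j=\sum_{i\le j}C_i$ and $T_j=\sum_{i>j}C_i$. We write $\mathbb E_w$ for the Gaussian expectation with $n$ independent components of covariance $w$. For $j<N$, we regard $w_j$ as a covariance on $\Lambda$.

### 3.2 Coordinates and estimates

At scale $j$, the torus is paved by *blocks* of side $L^j$. A *polymer* $X$ is a union of blocks, and $|X|_j$ is their number. Blocks that touch belong to the same connected component. The renormalisation group coordinates give a representation

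$$\mathbb E_{w_j}e^{-V_0(\Lambda,\varphi+\xi)}=e^{-u_j|\Lambda|}Z_j(\varphi),\qquad Z_j=\sum_X\prod_{B\not\subset X}I_j(B)\prod_{Y\in\mathrm{Comp}(X)}K_j(Y),\tag{3.2}$$

where the expectation acts on $\xi$, and

$$I_j(B)=e^{-V_j(B)}(1+W_j(B)),\qquad V_j=a_j\tau^3+g_j\tau^2+\nu_j\tau+z_j\tau_\Delta.$$

Initially, $u_0$, $W_0$ and $K_0$ vanish. We identify $V_j$ with the vector $(a_j,L^jg_j,L^{2j}\nu_j,z_j)$, with the maximum norm. A constant $u$ is measured by $L^{3j}|u|$.

Let $\phi=L^{j/2}\varphi$ and $\nabla_j=L^j\nabla$. Let $p_\Phi\ge2$ be the number of lattice derivatives in the norms of [BLS]. Let $B^*$ be the cube of points within distance $r_0L^j$ of $B$, with $r_0$ a large fixed constant. We define

$$[\phi]_B=\max_{1\le|\beta|\le p_\Phi}\max_{B^*}|\nabla_j^\beta\phi|,\qquad\|\phi\|_B=\max_{B^*}|\phi|+[\phi]_B,\qquad\|\phi\|_X=\max_{B\subset X}\|\phi\|_B.$$

The next theorem collects results of [BLS, Section 2 and Appendix B], where the estimates of [BS4, BS5, BBS3] are carried over to this model.

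**Theorem 3.1.** *Fix $\kappa>0$. Let $L$ and $C_{\mathcal D}$ be large and let $a$ be small. There are a sequence $\tilde a_j$ comparable with $a/(1+aj)$, norms $\|K\|$, and a constant $C_{RG}$, such that for $j+1<N$ the renormalisation group map is defined on the convex domain*

$$\mathbb D_j=\{a_j>C_{\mathcal D}^{-1}\tilde a_j,\ \ |V_j|<C_{\mathcal D}\tilde a_j,\ \ \|K_j\|<4C_{RG}\tilde a_j^3\}.$$

*(i) The map preserves (3.2), and the resulting $u_j,V_j$ do not depend on $N$. It has the form*

$$u_{j+1}-u_j+V_{j+1}=V_{\rm pt}(V_j)+R_+(V_j,K_j),\qquad K_{j+1}=K_+(V_j,K_j).$$

*Here $V_{\rm pt}$ is the polynomial map of degree two given in (3.6), and its coefficients are bounded uniformly in $j$.*

*(ii) The maps $R_+,K_+$ are smooth, $\|K_+\|\le C_{RG}\tilde a_{j+1}^3$, $\|D_KK_+\|\le1$, and*

$$\|D_V^lD_K^{l'}R_+\|+\|D_V^lD_K^{l'}K_+\|\le C\tilde a_j^{3-l-3l'}\qquad(l+l'\le2).\tag{3.3}$$

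*(iii) On $\mathbb D_j$, $|W_j(B)|\le C\tilde a_j^2(1+\|\phi\|_B)^{10}$. There is $\sigma\in(0,\frac1{100})$, independent of $\kappa$, such that for connected $X$ and $0\le r\le6$, the $r$-th derivative of $K_j(X)$ in a direction $f$ obeys*

$$|D^rK_j(X,0;f)|\le C\tilde a_j^{3+2\sigma(|X|_j-8)_+}\|f\|_X^r,\tag{3.4}$$

$$|D^rK_j(X,\phi;f)|\le C\tilde a_j^{\frac12+\frac r6+2\sigma(|X|_j-8)_+}\|f\|_X^r\prod_{B\subset X}e^{\kappa[\phi]_B^2}.\tag{3.5}$$

*(iv) There are $z_0,g_c,\nu_c=O(a)$ such that the flow started from (2.1) with $(g,\nu)=(g_c,\nu_c)$ lies in $\mathbb D_j$ for all $j$.*

Part (iii) spells out the norms of [BS5, Section 1.7] with the parameters of [BLS, Appendix B.1]. The bounds (3.4) and (3.5) are the two components of $\|K\|$, whose field scales are $\ell_0L^{-j/2}$ and $k_0\tilde a_j^{-1/6}L^{-j/2}$. Multiplication by a smooth cutoff bounds the local field norms of those references by ours. Their large-field regulator is unchanged when a constant is added to the field, so it is at most $\prod_Be^{C\ell_0^{-2}[\phi]_B^2}$. The parameter $\ell_0$ need only be large, and we choose it so that $C\ell_0^{-2}\le\kappa$. We fix $\kappa$ in Section 5.1.

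In (iv), the coupling constants are $O(\tilde a_j)$, with constants that come from perturbation theory and do not depend on $C_{\mathcal D}$. We take $C_{\mathcal D}$ so large that this flow obeys the conditions on $V_j$ with $C_{\mathcal D}/2$ in place of $C_{\mathcal D}$.

The perturbative map is

$$V_{\rm pt}(V)=e^{\mathcal L}V-Q_{j+1}(e^{\mathcal L}V)+e^{\mathcal L}Q_j(V),\qquad Q_j(V)=\tfrac12\mathrm{Loc}_x\,F_{w_j}(V_x,V(\Lambda)),\tag{3.6}$$

with the gradient terms merged by summation by parts [BBS2]. Here $e^{\mathcal L}$ is convolution with covariance $C_{j+1}$. The form $F_w(A,B)$ is the sum over $r\ge1$ of $1/r!$ times the $r$-fold contraction of $A$ with $B$ by $w$. The projection Loc preserves the Taylor polynomial of degree six of the restriction to constant fields.

### 3.3 Transformed variables

The following change of variables is a variant of those in [BBS2, BLS]. Let $v:\mathbb R^n\to\mathbb R$ be the restriction of $V$ to constant fields, taken modulo additive constants. Let $\Delta_n$ be the Laplacian on $\mathbb R^n$, and set

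$$S_t=e^{t\Delta_n/2},\qquad|D^rv|^2=\sum_{i_1,\dots,i_r}(\partial_{i_1}\cdots\partial_{i_r}v)^2,\qquad w^{(r)}=\sum_xw(x)^r.$$

On constant fields, $Q_j=Q_j'+Q_j''$. Here $Q'_j$ is the part of degree at most six of $\frac12w_j^{(1)}|Dv|^2+\frac14w_j^{(2)}|D^2v|^2$, and

$$Q_j''=\sum_{r\ge3}\frac{w_j^{(r)}}{2\,r!}|D^rv|^2+\tfrac12z\,(w_j,-\Delta w_j)\,\Delta_nv.$$

We define $x_j=(\hat a_j,\hat g_j,\hat\nu_j,z_j)$ by

$$\hat v_j=S_{T_j(0)}\big(v_j+Q_j'(v_j)\big)=\hat a_j\tau^3+L^{-j}\hat g_j\tau^2+L^{-2j}\hat\nu_j\tau.\tag{3.7}$$

By (3.1), $T_j(0)=O(L^{-j})$, $w_j^{(1)}=O(L^{2j})$ and $w_j^{(2)}=O(L^j)$. Thus $V_j\mapsto x_j$ is a polynomial map with bounded coefficients, and it has a smooth inverse near $0$, uniformly in $j$. At $j=0$ it is linear and triangular with unit diagonal.

We write $O_2(\cdots)$ for a quadratic form in the listed variables with bounded coefficients, and $O_3$ for a function obeying the bounds (3.3).

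**Lemma 3.2.** *With $\beta_j=6(3n+22)(w_{j+1}^{(3)}-w_j^{(3)})=O(1)$,*

$$\begin{aligned}\hat a_{j+1}&=\hat a_j-\beta_j\hat a_j^2+O_3,\\ \hat g_{j+1}&=L(1-\gamma\beta_j\hat a_j)\hat g_j+O_2(\hat a_j,z_j)+O_3,\\ \hat\nu_{j+1}&=L^2\hat\nu_j+O_2(\hat a_j,\hat g_j,z_j)+O_3,\\ z_{j+1}&=z_j+O_2(x_j)+O_3.\end{aligned}\tag{3.8}$$

*Proof.* All the maps being composed have bounded coefficients, so we need only identify the terms of first and second order. The equation for $z$ is immediate from (3.6). By (3.6)–(3.7), the $Q'$ terms cancel to second order, and

$$\hat v_{j+1}=\hat v_j+S_{T_j(0)}Q_j''(V_j)-S_{T_{j+1}(0)}Q''_{j+1}(e^{\mathcal L}V_j)+O_3.$$

We use the identity $S_t|D^rv|^2=\sum_{l\ge0}\frac{t^l}{l!}|D^{r+l}S_tv|^2$. It shows that the second-order part is

$$-\tfrac1{12}(w^{(3)}_{j+1}-w_j^{(3)})|D^3\hat v_j|^2$$

plus multiples of $z_j\Delta_n\hat v_j$ and of $|D^r\hat v_j|^2$ with $r\ge4$. These additional terms contribute nothing to the coefficient of $\tau^3$. Their contribution to $\tau^2$ involves only $\hat a_j,z_j$. No term involves $\hat\nu_j$.

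For a function $f(\tau)$, we have $|D^3f|^2=8\tau^3(f''')^2+24\tau^2f'''f''+6(n+2)\tau(f'')^2$. With $f=a\tau^3+g\tau^2$, this gives

$$\tfrac1{12}|D^3f|^2=6(3n+22)a^2\tau^3+12(n+4)ag\tau^2+2(n+2)g^2\tau.$$

Since $12(n+4)=6(3n+22)\gamma$, the lemma follows. ∎

## 4 Renormalisation group flow

We now study the flows obtained by varying $(g,\nu)$, with $a_0$ and $z_0$ fixed. Let $x_j^c$ be the flow of Theorem 3.1(iv), and let $\alpha_j=\hat a_j^c$. This sequence is comparable with $\tilde a_j$, so $\sum_j\alpha_j^2=O(a)$.

### 4.1 The tricritical flow

**Lemma 4.1.** *The sequence $\alpha_j$ obeys (2.2), and $\hat g_j^c,\hat\nu_j^c=O(\alpha_j^2)$.*

*Proof.* By (3.8), $\alpha_{j+1}^{-1}=\alpha_j^{-1}+\beta_j+O(\alpha_j)$. Hence $\alpha_j^{-1}=6(3n+22)w_j^{(3)}+o(j)$. On the support of $w_j$, it differs by $O(L^{-j})$ from the Green function, which is asymptotic to $(4\pi|x|)^{-1}$. Therefore $w_j^{(3)}\sim j\log L/(16\pi^2)$, which gives (2.2).

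Also by (3.8), $|\hat g_j^c|\le L^{-1}|\hat g_{j+1}^c|+C\alpha_j^2$. Since $\hat g^c_j$ is bounded, iteration gives $\hat g^c_j=O(\alpha_j^2)$. The same argument applies to $\hat\nu^c_j$. ∎

### 4.2 Displacement of the initial condition

Consider the flows from $(g,\nu)$ and $(g',\nu')$. Let $\mathsf n_i$ and $\mathsf g_i$ be the differences of their coordinates $\hat\nu_i$ and $\hat g_i$, and let

$$\mathsf e_i=\max\{|\hat a_i-\hat a_i'|,\ |z_i-z_i'|,\ \alpha_i^{-1}\|K_i-K_i'\|\}.$$

If both flows lie in $\mathbb D_i$, then (3.8), Theorem 3.1(ii) and the mean value theorem give

$$\begin{aligned}\mathsf n_{i+1}&=L^2\mathsf n_i+O(\alpha_i^2)|\mathsf n_i|+O(\alpha_i)(|\mathsf g_i|+\mathsf e_i),\\ \mathsf g_{i+1}&=L(1-\gamma\beta_i\hat a_i')\mathsf g_i+O(\alpha_i^2)(|\mathsf n_i|+|\mathsf g_i|)+O(\alpha_i)\mathsf e_i,\\ \mathsf e_{i+1}&\le(1+O(\alpha_i))\mathsf e_i+O(\alpha_i)(|\mathsf n_i|+|\mathsf g_i|).\end{aligned}\tag{4.1}$$

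Let $\Pi_i=L^i(\alpha_i/\alpha_0)^\gamma$. The next lemma is the analogue, for finite displacements in two directions, of the derivative estimate in [BBS1, Section 8.3].

**Lemma 4.2.** *Suppose that both flows lie in $\mathbb D_i$ for $i<j$. The following hold for $i\le j$.*

*(i) If $g=g'$, then*

$$|\mathsf g_i|+\mathsf e_i\le C\alpha_i|\mathsf n_i|,\qquad\mathsf n_i=L^{2i}(\nu-\nu')\prod_{l<i}(1+O(\alpha_l^2)).\tag{4.2}$$

*(ii) If $(g',\nu')=(g_c,\nu_c)$ and $\mathsf n_j=0$, then*

$$|\mathsf n_i|+\mathsf e_i\le C\alpha_i|\mathsf g_i|,\qquad\mathsf g_i=s\,\Pi_i\prod_{l<i}(1+O(\alpha_l^2)).\tag{4.3}$$

*Proof.* (i) Initially $\mathsf g_0=\mathsf e_0=0$. Suppose that $|\mathsf g_i|+\mathsf e_i\le C_1\alpha_i|\mathsf n_i|$. Then (4.1) gives

$$\mathsf n_{i+1}=L^2(1+O(\alpha_i^2))\mathsf n_i,\qquad|\mathsf g_{i+1}|+\mathsf e_{i+1}\le(2LC_1+C)\alpha_i|\mathsf n_i|.$$

This advances the induction if $L$ and $C_1$ are large.

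(ii) By (4.1), the inequality $|\mathsf n_i|>\max\{|\mathsf g_i|,\mathsf e_i\}$ propagates from $i$ to $i+1$. It fails at $j$, so it fails at every $i\le j$. Since $\mathsf e_0=0$, induction as in (i) now gives

$$\mathsf e_i\le C\alpha_i|\mathsf g_i|,\qquad\mathsf g_{i+1}=L(1-\gamma\beta_i\alpha_i+O(\alpha_i^2))\mathsf g_i.$$

The product formula follows, since $1-\gamma\beta_i\alpha_i=(\alpha_{i+1}/\alpha_i)^\gamma(1+O(\alpha_i^2))$. Finally, $|\mathsf n_i|\le2L^{-2}|\mathsf n_{i+1}|+C\alpha_i|\mathsf g_i|$, and backward induction from $\mathsf n_j=0$ bounds $\mathsf n_i$. ∎

### 4.3 Construction of $\nu_\circ$

Fix $\eta_0\in(0,1)$ so small that $|x_i-x_i^c|\le8\eta_0\alpha_i$ implies the conditions on $V_i$ in $\mathbb D_i$. We call a flow *good up to $j$* if this inequality holds for $i\le j$. The condition on $K_i$ is then automatic, by Theorem 3.1(ii).

Induction on the scale, using (4.2), gives the following statement.

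> (W) If the flow from $(g,\nu')$ obeys $|x_i-x_i^c|\le3\eta_0\alpha_i$ for $i\le j$, and if $|\nu-\nu'|\le2\eta_0\alpha_jL^{-2j}$, then the flow from $(g,\nu)$ is good up to $j$.

Let $s_j=\eta_0\alpha_j/\Pi_j$, which decreases to $0$. The next proof is a shooting argument in the manner of [BSi].

**Lemma 4.3.** *For $|s|\le s_j$ there is a unique $\nu^{(j)}(g)$ whose flow is good up to $j$ and has $\hat\nu_j=\hat\nu_j^c$. It is continuous in $g$, and for $|s|\le s_{j+1}$,*

$$|\nu^{(j+1)}-\nu^{(j)}|\le C\alpha_j^2L^{-2j}.\tag{4.4}$$

*Proof.* Uniqueness follows from (4.2). Continuity follows from uniqueness, because the defining conditions are closed.

For $j=0$ the equation is linear, and it defines $\nu^{(0)}$ for every $g$. Suppose that $\nu^{(j)}$ exists and $|s|\le s_{j+1}$. By (4.3) and one more use of (4.1), its flow obeys $|x_i-x_i^c|\le2\eta_0\alpha_i$ for $i\le j+1$, and $|\hat\nu_{j+1}-\hat\nu^c_{j+1}|\le C\alpha_j^2$. By (W) and (4.2), varying $\nu$ moves $\hat\nu_{j+1}$ by at least $\eta_0\alpha_{j+1}$ in either direction while the flow remains good. The intermediate value theorem gives $\nu^{(j+1)}$, and (4.2) gives (4.4). ∎

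We define $\nu_\circ=\nu^{(0)}$ for $|s|\ge s_0$, and $\nu_\circ=\nu_c$ for $s=0$. On each of the two intervals $s_{J+1}\le|s|\le s_J$, we define $\nu_\circ$ as $\nu^{(J)}$ plus the affine function of $s$ which vanishes at $|s|=s_J$ and makes $\nu_\circ=\nu^{(J+1)}$ at $|s|=s_{J+1}$. On these intervals, (4.4) gives

$$\nu_\circ-\nu^{(J)}=O(\alpha_J^2L^{-2J})=o(|s|)\qquad(s\to0).\tag{4.5}$$

By (4.3), $\nu^{(J)}-\nu_c=O(|s|)$. Thus $\nu_\circ$ is continuous, and $\nu_\circ=O(a+|g|)$.

### 4.4 The Landau polynomial

Let $\lambda_q=4\sum_{i=1}^3\sin^2(q_i/2)$ and $f_0=\frac n2\int_{[-\pi,\pi]^3}\log\frac{\lambda_q}{2\pi}\frac{dq}{(2\pi)^3}$. For a constant field $m\in\mathbb R^n$, we define

$$\mathcal U_j(g,\nu;m)=\alpha_j^{-1}L^{3j}\Big(f_0+u_j+\mathbb E_{T_j}V_{j,0}(L^{-j/2}m+\varphi)\Big).\tag{4.6}$$

**Proposition 4.4.** *Let $\eta=\eta_0/2$. The function $\nu_\circ$ is differentiable at $g_c$, and there are $c_g,c_\nu=1+O(a)$ with the following property. If $|y_2|\le\eta$ and $|y_1|\le2\eta$, then the flow from $(g,\nu)$ is good up to $j$, and*

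$$\Big|\mathcal U_j(g,\nu;m)-\mathsf l(y_1)-\big(\tfrac18|m|^6+\tfrac14y_2|m|^4+\tfrac12y_1|m|^2\big)\Big|\le\epsilon_j(1+|m|^6),\tag{4.7}$$

*where $\mathsf l$ is an affine function depending only on $j$ and $g$. For $j=0$, (4.7) also holds when $|y_1|,|y_2|\le\Theta+1$.*

*Proof.* Let $|s|\le s_j$ and $|t|\le\frac32\eta_0\alpha_jL^{-2j}$. This range contains the stated one, for any $c_g,c_\nu=1+O(a)$. Choose $J\ge j$ with $s_{J+1}<|s|\le s_J$. For $s=0$, read $\nu_c$ for $\nu^{(J)}$. By (4.3), (4.5) and (W), the flow is good up to $j$.

We compare this flow with the flow from $(g,\nu^{(J)})$ by (4.2), and the latter with the tricritical flow by (4.3). With Lemma 4.1, this gives

$$\hat a_j=\alpha_j+O(\alpha_j^2),\qquad\hat g_j=\pi_g\Pi_js+O(\alpha_j^2),\qquad\hat\nu_j=\pi_\nu L^{2j}t+O(\alpha_j^2),\tag{4.8}$$

where $\pi_\nu,\pi_g=1+O(a)$ are the products in (4.2) and (4.3).

*Convergence of the products.* Let $j\to\infty$, so that $s,t\to0$. For fixed $i$, $x_i$ is a smooth function of $(g,\nu)$ near $(g_c,\nu_c)$. Each factor $\mathsf n_{l+1}/(L^2\mathsf n_l)$ of $\pi_\nu$ therefore converges to the corresponding ratio of $\nu$-derivatives at that point. By dominated convergence, $\pi_\nu$ tends to a constant $c_\nu$.

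Next, let $\varsigma$ be a limit point of the bounded ratio $(\nu^{(J)}-\nu_c)/s$. By (4.3), $|(\partial_g+\varsigma\partial_\nu)\hat\nu_i|\le C\Pi_i$ at $(g_c,\nu_c)$, for all $i$. By (4.2), $\partial_\nu\hat\nu_i\ge\frac12L^{2i}$, so at most one $\varsigma$ has this property. With (4.5), this shows that $\nu_\circ$ is differentiable at $g_c$. It also shows that each factor of $\pi_g$ converges, so $\pi_g$ tends to a constant $c_g$.

*Dependence on $m$.* Up to a constant, the expectation in (4.6) is $S_{T_j(0)}v_j$. By (3.7), its scaled coefficients differ from $\hat a_j,\hat g_j,\hat\nu_j$ by $O(\alpha_j^2)$. With (4.8), this proves (4.7) with $\mathcal U_j(g,\nu;0)$ in place of $\mathsf l(y_1)$.

*The constant term.* Let primes denote $\nu$-derivatives, and measure $X_i=(x_i,K_i)$ in the norm $\max\{|x|,\alpha_i^{-1}\|K\|\}$. By (4.2), $|x_i'|\le CL^{2i}$ and $\|K_i'\|\le C\alpha_i^2L^{2i}$. By (4.1), the derivative of one step of the map has norm at most $2L^2$. The chain rule and (3.3) give

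$$|X_{i+1}''|\le2L^2|X_i''|+CL^{4i},$$

and hence $|X_i''|\le CL^{4i}$. In the same way, $|(u_{i+1}-u_i)''|\le CL^{-3i}L^{4i}$. The second $\nu$-derivative of the bracket in (4.6), at $m=0$, is thus $O(L^j)$. In terms of $y_1$, this says that $\partial_{y_1}^2\mathcal U_j(g,\nu;0)=O(\alpha_j)$. So $\mathcal U_j(g,\nu;0)$ is affine up to a negligible error.

For $j=0$, $\mathcal U_0$ is affine in $(g,\nu)$, and $\nu_\circ-\nu^{(0)}=O(a^2)$ by (4.4). Hence (4.8) and (4.7) hold on any bounded range of $y_1,y_2$. ∎

## 5 Integration of the remaining scales

In this section, we show that $\mathcal U_j$ describes the free energy. For a probability density $\mu$ on $(\mathbb R^n)^\Lambda$, let

$$\mathcal F_{g,\nu}(\mu)=|\Lambda|^{-1}\int\big(H|_{h=0}+\log\mu\big)\,\mu\,d\varphi.$$

Let $\bar\varphi=|\Lambda|^{-1}\sum_x\varphi_x$ and $\hat\varphi(q)=|\Lambda|^{-1/2}\sum_xe^{iq\cdot x}\varphi_x$. We say that $\mu$ obeys the *infrared bound* if

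$$\mu(|\hat\varphi^i(q)|^2)\le2/\lambda_q\qquad(q\ne0,\ 1\le i\le n).\tag{5.1}$$

**Proposition 5.1.** *Fix $A\ge1$ and let $a$ be small. Suppose that the flow from $(g,\nu)$ is good up to $j$, or that $j=0$ and $|g|,|\nu|\le Aa_0$. Let $m\in\mathbb R^n$ with $|m|\le A$.*

*(i) If $0\le y_0\le A$, then*

$$-\alpha_j^{-1}L^{3j}p(g,\nu,h)\le\mathcal U_j(g,\nu;m)-y_0m^1+\epsilon_j.$$

*(ii) Let $\mu_N$ be translation invariant densities with $\mathcal F_{g,\nu}(\mu_N)$ finite. Suppose that they obey (5.1), and that $\mu_N(|\bar\varphi-L^{-j/2}m|^2)\to0$. Then*

$$\alpha_j^{-1}L^{3j}\liminf_{N\to\infty}\mathcal F_{g,\nu}(\mu_N)\ge\mathcal U_j(g,\nu;m)-\epsilon_j.$$

Throughout the section, we drop the subscript $j$ from $\alpha,V,W,I,K,Z$, and regard these functions as functions of $\phi$. We write $\mathcal N=|\Lambda|L^{-3j}$ for the number of blocks, and take $N$ large depending on $j$ and $a$.

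### 5.1 Gaussian estimates

We introduce a second scale $k=j+\lceil\frac16\log_L\alpha^{-1}\rceil$. Let $\Gamma=w_k-w_j$. Let $T$ be the covariance on $\Lambda$ with

$$\hat T(q)=\sum_{i>k}\hat C_i(q)\quad(q\ne0),\qquad\hat T(0)=1.$$

With $P_0$ the projection onto constant fields,

$$(w_j+\Gamma+T)^{-1}=-\Delta+c_*^{-1}P_0,\qquad c_*=\hat w_k(0)+1\le CL^{2k}.\tag{5.2}$$

Let $\xi,\zeta,\psi$ be independent Gaussian fields with covariances $w_j$, $L^j\Gamma$ and $L^jT$. We write $\mathbb P,\mathbb E$ for their joint law and expectation.

By (3.1), $\hat C_i(q)\le C_rL^{2i}(1+L^{2i}\lambda_q)^{-r}$ for every $r$. Summation gives

$$\sum_{i>l}\hat C_i(q)\le C_r\lambda_q^{-1}(1+L^{2l}\lambda_q)^{-r}.\tag{5.3}$$

The lattice Sobolev inequality, obtained by iterating its one-dimensional version, gives

$$\|\phi\|_B^2\le C\sum_{|\beta|\le p_\Phi+3}L^{-3j}\sum_{x\in B^*}|\nabla_j^\beta\phi_x|^2.\tag{5.4}$$

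The same bound holds for $[\phi]_B^2$ without the term $\beta=0$.

**Lemma 5.2.** *We have $\mathbb E\|\psi\|_B^2\le C\alpha^{1/6}$. There is $c_0>0$, independent of $\kappa$ and $A$, such that $\phi=\zeta+\psi$ obeys*

$$\mathbb E\,e^{c_0\|\phi\|_B^2}\le e,\qquad\mathbb E\,e^{c_0\sum_{B\subset X}[\phi]_B^2}\le e^{|X|_j}\quad\text{for every polymer }X.$$

*Proof.* By (5.3), $\mathbb E|\nabla_j^\beta\psi_x|^2\le CL^{-(k-j)}$ and $\mathbb E|\nabla_j^\beta\phi_x|^2\le C$. With (5.4), this proves the first claim.

Let $Q$ be a non-negative quadratic form whose eigenvalues, relative to the covariance, are at most $q_0$. Then $\mathbb Ee^{cQ}\le e^{2c\mathbb EQ}$ for $cq_0\le\frac14$. For the first exponential moment, we take $Q$ from (5.4) and use $q_0\le\mathbb EQ\le C$. For the second, we sum (5.4), without $\beta=0$, over $B\subset X$. Then $\mathbb EQ\le C|X|_j$. By (5.3), with $r$ large,

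$$q_0\le C\sup_q\sum_{l=1}^{p_\Phi+3}(L^{2j}\lambda_q)^{l-1}(1+L^{2j}\lambda_q)^{-r}\le C.\qquad∎$$

We now fix

$$\kappa=c_0\sigma/40,\qquad R^2=20c_0^{-1}\log\alpha^{-1},\qquad\text{so that}\qquad e^{\kappa R^2}=\alpha^{-\sigma/2},\quad e^{-c_0R^2/2}=\alpha^{10}.$$

Let $\bar V(B,\phi)$ be $\alpha^{-1}V(B,\phi)$, truncated to the interval $[-R^7,R^7]$.

### 5.2 Pointwise bounds

**Lemma 5.3.** *For every $\phi$,*

$$\log Z(\phi)\le-\alpha\sum_B\bar V(B,\phi)+\alpha^{1+\sigma/3}\mathcal N+2\kappa\sum_B[\phi]_B^2\mathbb 1_{[\phi]_B>R}.\tag{5.5}$$

*If $[\phi]_B\le R$ and $\|\phi\|_B\le2R$ for all $B$, then*

$$\log Z(\phi)\ge-\alpha\sum_B\bar V(B,\phi)-\alpha^{1+\sigma/3}\mathcal N.\tag{5.6}$$

*Proof.* Note that $Z>0$, by (3.2). Let $\vartheta_B=\min\{1,\alpha(1+\|\phi\|_B)^6\}$. We bound $K$ in two ways. The first is (3.5) with $r=0$. The second is Taylor's formula at $\phi=0$, with (3.4) for the terms of order at most five and (3.5) for the remainder of order six. Taking the better of the two gives, for connected $Y$,

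$$|K(Y)|\le\alpha^{\sigma|Y|_j}\Big(\sum_{B\subset Y}\vartheta_B\Big)\prod_{B\subset Y}e^{\kappa[\phi]_B^2}.\tag{5.7}$$

Also, by the form of $V$,

$$\alpha^{-1}V(B)\ge c\min_B|\phi|^6-C(1+[\phi]_B^2),\qquad\|\phi\|_B\le\min_B|\phi|+C[\phi]_B.\tag{5.8}$$

We divide the blocks into three types. For each we define a weight $\omega(B)\ge\max\{|I(B)|,\frac12\}$.

*Small blocks:* $[\phi]_B\le R$ and $\|\phi\|_B\le R^2$. Here $|V(B)|\le C\alpha R^{12}$ and $|W(B)|\le C\alpha^2R^{20}$. We take $\omega(B)=e^{-V(B)+\alpha^{3/2}}$.

*Large blocks:* $[\phi]_B\le R$ and $\|\phi\|_B>R^2$. Let $u=\alpha\|\phi\|_B^6$. By (5.8), $V(B)\ge cu$. Since $|W(B)|\le C\alpha^{1/3}u^{5/3}$, we have $|I(B)|\le e^{-cu/2}$. We take $\omega(B)=e^{-c_1\min\{1,u\}}$, with $c_1=\frac12\min\{c,1\}$.

*Rough blocks:* $[\phi]_B>R$. By (5.8), $|I(B)|\le C(1+[\phi]_B)^{10}e^{C\alpha[\phi]_B^2}$. We take $\omega(B)=e^{\kappa[\phi]_B^2}$.

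In all three cases, $e^{\kappa[\phi]_B^2}/\omega(B)\le2\alpha^{-\sigma/2}$. At most $C^l$ connected polymers with $l$ blocks contain a given block. Hence (3.2) and (5.7) give

$$\log Z\le\sum_B\log\omega(B)+\sum_{Y\text{ connected}}\frac{|K(Y)|}{\prod_{B\subset Y}\omega(B)}\le\sum_B\big(\log\omega(B)+C\alpha^{\sigma/2}\vartheta_B\big).$$

For a small block, $\alpha\bar V(B)\le V(B)$ by (5.8), so the summand is at most $-\alpha\bar V(B)+\alpha^{1+\sigma/3}$. For a large block it is at most $-\frac12c_1\alpha R^{12}\le-\alpha R^7$. For a rough block it is at most $2\kappa[\phi]_B^2-\alpha R^7$. Since $\bar V\le R^7$, this proves (5.5).

Under the hypothesis of (5.6), all blocks are small, $V(B)=\alpha\bar V(B)$, and $|\log I(B)+V(B)|\le\alpha^{3/2}$. The ratio $Z/\prod_BI(B)$ is the partition function of a gas of connected polymers that do not touch. By (5.7), its activities obey

$$|\mathsf z(Y)|\le C\alpha R^6|Y|_j(2\alpha^{\sigma/2})^{|Y|_j}.$$

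With $\delta=\frac12\alpha^{1+\sigma/3}$, the sum of $|\mathsf z(Y')|e^{\delta|Y'|_j}$ over all $Y'$ that touch $Y$ is therefore at most $\delta|Y|_j$. By the Kotecký–Preiss theorem [KP], the logarithm of the ratio is at most $\delta\mathcal N$ in absolute value. ∎

### 5.3 Integration between the two scales

With $\psi$ held fixed, let

$$G_B(\psi)=\mathbb E_\zeta\bar V(B,m+\zeta+\psi),\qquad X_B=\bar V(B,m+\zeta+\psi)-G_B(\psi).$$

Let

$$\mathsf u=\alpha^{-1}L^{3j}\,\mathbb E_{T_j}V_{j,0}(L^{-j/2}m+\varphi)=\lim_{N\to\infty}\alpha^{-1}\mathbb EV(B,m+\zeta+\psi).$$

**Lemma 5.4.** *(i) For every $\psi$ and $|\theta|\le2$, $\ \mathbb E_\zeta\,e^{\theta\alpha\sum_BX_B}\le e^{\alpha^{4/3}\mathcal N}$.*

*(ii) If $\psi$ has any law under which the mean of $\|\psi\|_B^2$ is $O(\alpha^{1/6})$, then the mean of $|G_B(\psi)-\mathsf u|$ is $O(R^{-7})$.*

*Proof.* (i) We use a colouring argument, as in [Ja]. Since $\Gamma$ has range less than $L^k$, the blocks can be given $D\le CL^{3(k-j)}\le C\alpha^{-1/2}$ colours so that the $X_B$ of any one colour are independent. Each $X_B$ is centred and lies in an interval of length $2R^7$. Hölder's inequality over the colours and Hoeffding's lemma bound the expectation by $\exp(2D\alpha^2R^{14}\mathcal N)$.

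(ii) Considering separately $\|\psi\|_B\le1$ and $\|\psi\|_B>1$, we obtain

$$|\bar V(B,m+\zeta+\psi)-\bar V(B,m+\zeta)|\le\big(C(1+\|\zeta\|_B)^5+2R^7\big)\|\psi\|_B.$$

The moments of $\|\zeta\|_B$ are bounded, by Lemma 5.2 and Jensen's inequality. Hence $|G_B(\psi)-G_B(0)|\le CR^7\|\psi\|_B$. We apply this both to the given law and to the Gaussian law of $\psi$. It shows that $G_B(\psi)$ is within $CR^7\alpha^{1/12}$ of $\mathbb E\bar V(B,m+\zeta+\psi)$, in mean. Removing the truncation changes the last expectation by at most $R^{-7}\,\mathbb E(V(B)/\alpha)^2\le CR^{-7}$. ∎

### 5.4 Proof of Proposition 5.1

Let $\mathbf M=L^{-j/2}m$ and $\varphi=\mathbf M+\xi+L^{-j/2}(\zeta+\psi)$. By (5.2), the density of $\varphi$ under $\mathbb P$ is

$$\exp\Big(|\Lambda|(f_0+o(1))-\tfrac12(\varphi,-\Delta\varphi)-\frac{|\Lambda|}{2c_*}|\bar\varphi-\mathbf M|^2\Big),\tag{5.9}$$

where $o(1)$ is a constant that tends to $0$ as $N\to\infty$. We use the entropy inequality

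$$\mathbb E_{\mathbb Q}f\le\mathrm{Ent}(\mathbb Q|\mathbb P)+\log\mathbb Ee^f.\tag{5.10}$$

*Proof of (i).* We have $h\bar\varphi^1\ge h\mathbf M^1-\frac12h^2c_*-|\bar\varphi-\mathbf M|^2/(2c_*)$. With (5.9) and (3.2), this gives

$$\log\int e^{-H}d\varphi\ge|\Lambda|\big(h\mathbf M^1-\tfrac12h^2c_*-f_0-u_j+o(1)\big)+\log\mathbb EZ(m+\zeta+\psi).\tag{5.11}$$

Here $h^2c_*\le C\alpha^{5/3}L^{-3j}$.

Let $\Omega$ be the event that $\|\zeta+\psi\|_B\le R$ for all $B$. Royen's Gaussian correlation inequality [Ro] states that symmetric convex events are positively correlated under a centred Gaussian measure. With Lemma 5.2, it gives

$$\mathbb P(\Omega)\ge e^{-\alpha^2\mathcal N},\qquad\mathbb E(\|\psi\|_B^2\mid\Omega)\le\mathbb E\|\psi\|_B^2\le C\alpha^{1/6}.$$

By (5.10) with $\mathbb Q=\mathbb P(\cdot\mid\Omega)$, and by Lemma 5.4(i),

$$\alpha\,\mathbb E\Big(\sum_BX_B\Bigm|\Omega\Big)\le2\alpha^{4/3}\mathcal N.$$

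With Lemma 5.4(ii), it follows that $\mathbb E(\sum_B\bar V(B)\mid\Omega)\le(\mathsf u+CR^{-7})\mathcal N$. Since $Z>0$, we may restrict the last expectation in (5.11) to $\Omega$. Then (5.6) and Jensen's inequality give

$$\log\mathbb EZ(m+\zeta+\psi)\ge-\alpha(\mathsf u+CR^{-7})\mathcal N.$$

This proves (i), with the negligible sequence $\epsilon_j=CR^{-7}$. ∎

*Proof of (ii).* Let $\phi=\zeta+\psi$. Since $4\kappa\le c_0/2$, Lemma 5.2 gives

$$\mathbb E\,e^{4\kappa\sum_B[\phi]_B^2\mathbb 1_{[\phi]_B>R}}\le\mathbb E\prod_B\big(1+\alpha^{10}e^{c_0[\phi]_B^2}\big)\le(1+e\alpha^{10})^{\mathcal N}.$$

We combine this with (5.5), the Cauchy–Schwarz inequality and Lemma 5.4(i), and obtain

$$\mathbb E\Big(Z(m+\zeta+\psi)\,e^{\alpha\sum_BG_B(\psi)}\Big)\le e^{C\alpha^{1+\sigma/3}\mathcal N}.\tag{5.12}$$

Let $\mathbb Q$ be the law under which $\varphi$ has density $\mu_N$ and $(\xi,\zeta,\psi)$ has the same conditional law given $\varphi$ as under $\mathbb P$. Then $\mathrm{Ent}(\mathbb Q|\mathbb P)$ is the relative entropy of $\mu_N$ with respect to (5.9). We apply (5.10) with $f=-V_0(\Lambda,\varphi)+\alpha\sum_BG_B(\psi)$. By (3.2), (5.12) and the hypothesis on $\bar\varphi$,

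$$\mathcal F_{g,\nu}(\mu_N)\ge f_0+u_j+\frac{\alpha}{|\Lambda|}\sum_B\mathbb E_{\mathbb Q}G_B(\psi)-C\alpha^{1+\sigma/3}L^{-3j}+o(1).\tag{5.13}$$

It remains to show that $\psi$ is small under $\mathbb Q$. Given $\varphi$, the field $L^{-j/2}\psi$ is Gaussian with covariance at most $T$. Its mean is obtained from $\varphi-\mathbf M$ by the Fourier multiplier which equals $\lambda_q\hat T(q)\le1$ for $q\ne0$, and $1/c_*\le1$ for $q=0$. By (5.1), each component of each nonzero mode of the mean has second moment at most $2\lambda_q\hat T(q)^2\le2\hat T(q)$. The contribution of the zero mode tends to $0$ by hypothesis. Translation invariance therefore gives

$$\mathbb E_{\mathbb Q}|\nabla_j^\beta\psi_x|^2\le3\,\mathbb E|\nabla_j^\beta\psi_x|^2+o(1).$$

By (5.4), $\mathbb E_{\mathbb Q}\|\psi\|_B^2\le C\alpha^{1/6}$. Lemma 5.4(ii) and (5.13) complete the proof. ∎

## 6 Proof of Theorem 2.1

### 6.1 The torus measures

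Let $\mu_N$ be the Gibbs density proportional to $e^{-H}$. The torus has even side and $1+z_0\ge\frac12$. The theorem of Fröhlich, Simon and Spencer [FSS], which allows an arbitrary single-spin measure and hence an external field, shows that $\mu_N$ obeys (5.1).

Suppose that $p(g,\nu,\cdot)$ is differentiable at $h>0$, and let $M=M(g,\nu,h)$. By rotation invariance, the pressure is then differentiable as a function of a field in $\mathbb R^n$ at $he_1$, with gradient $Me_1$. For every $\delta>0$ there is thus $\theta>0$ such that, for large $N$ and each component $i$,

$$\mu_N\big(e^{\pm\theta|\Lambda|(\bar\varphi^i-M\delta_{i1})}\big)\le e^{\theta\delta|\Lambda|}.$$

It follows that

$$\mu_N(|\bar\varphi-Me_1|^2)\to0.\tag{6.1}$$

By convexity, along a subsequence $\mu_N(\tau_0)$ converges to some $\rho$, and $-\rho$ is a subgradient of $p(g,\cdot,h)$ at $\nu$. Along this subsequence, for every $\nu'$,

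$$\mathcal F_{g,\nu'}(\mu_N)\to-p(g,\nu,h)+hM+(\nu'-\nu)\rho.\tag{6.2}$$

**Lemma 6.1.** *For all $g,\nu$ and $h\ge0$, there is a subgradient $-\rho$ of $p(g,\cdot,h)$ at $\nu$ with the following property. If Proposition 5.1 applies to $(g,\nu')$ at scale $j$, and if $m=L^{j/2}M(g,\nu,h)<A$, then*

$$\alpha_j^{-1}L^{3j}\big(-p(g,\nu,h)+(\nu'-\nu)\rho\big)+y_0m\ge\mathcal U_j(g,\nu';me_1)-\epsilon_j.\tag{6.3}$$

*Proof.* If $h>0$ is a point of differentiability, this follows from Proposition 5.1(ii) and (6.1)–(6.2). In general, take points of differentiability $h_l\downarrow h$. Then $M(g,\nu,h_l)\to M(g,\nu,h)$. The corresponding subgradients are bounded, and any limit point is a subgradient at $h$. ∎

### 6.2 Completion of the proof

*Proof of Theorem 2.1.* The sequence $\alpha_j$, the constants $\eta,c_g,c_\nu$ and the function $\nu_\circ$ were constructed in Section 4. We first show that $m=L^{j/2}M$ is bounded.

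Under the hypotheses of the theorem, $|g|,|\nu|,h\le Ca_0$. Let

$$H_G=\tfrac12(1+z_0)(\varphi,-\Delta\varphi)+a_0\sum_x\tau_x,$$

and let $p_G$ be its pressure. For fields $h'\le h+a_0$, we have $H\ge H_G-Ca_0|\Lambda|$, so $p(g,\nu,h')\le p_G+Ca_0$. The Gaussian moments are bounded uniformly in $a_0$, since the dimension is 3. Jensen's inequality therefore gives $p(g,\nu,h)\ge p_G-Ca_0$. By convexity,

$$M\le a_0^{-1}\big(p(g,\nu,h+a_0)-p(g,\nu,h)\big)\le A_0$$

for a constant $A_0$.

At each scale $i\le j$, the value of $y_0$ is at most $\Theta$. By (4.6) and the bounds on $V_i$, there is a constant $A_1$ such that

$$\mathcal U_i(g,\nu;xe_1)-y_0x\ge\mathcal U_i(g,\nu;0)+3\qquad(x\ge A_1,\ i\le j).\tag{6.4}$$

We fix $A>\max\{A_0,L^{1/2}A_1\}$, large enough that it also exceeds every minimiser of $U$ and that Proposition 5.1 covers the range allowed at $j=0$. We then take $a$ so small that $\epsilon_i\le1$ for all $i$.

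Suppose that $x=L^{i/2}M<A$, as is the case for $i=0$. By (6.3) with $\nu'=\nu$, and by Proposition 5.1(i) at the zero vector, the left-hand side of (6.4) is at most $\mathcal U_i(g,\nu;0)+2$. Hence $x<A_1$, and so $L^{(i+1)/2}M<A$. By induction, $m<A$.

We now compare (6.3), at $\nu'=\nu$, with Proposition 5.1(i) at a minimiser of $U$. With (4.7), this proves (2.4).

Finally, we compare (6.3) with Proposition 5.1(i) at $me_1$. Let $\nu'$ correspond to $y_1'=y_1\pm\eta$, which Proposition 4.4 permits. With (4.7), and with $\mathsf l'$ the slope of $\mathsf l$, we obtain

$$\pm\eta\,c_\nu^{-1}L^j\rho\ge\mathcal U_j(g,\nu';me_1)-\mathcal U_j(g,\nu;me_1)-2\epsilon_j\ge\pm\eta\big(\mathsf l'+\tfrac12m^2\big)-C\epsilon_j.$$

This is (2.5), with $k_j(g)=\mathsf l'$. ∎

## A Large negative $g$

When the wells are far apart, the renormalisation group is not needed. The following argument is in the spirit of [BC].

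**Lemma A.1.** *Let $\theta\ge1$, $g=-2a_0\theta$ and $\nu=a_0\theta^2y$. The hypotheses of Lemma 2.2 hold with*

$$\Phi(y)=-\frac{p(g,\nu,0)}{a_0\theta^3},\qquad\tau(y)=\frac{M(g,\nu)^2}{2\theta},\qquad\epsilon=\frac C\theta.$$

*Proof.* Let $y\in[0,2]$. The single-spin potential is $v(\varphi_x)=a_0\theta^3P_y(\tau_x/\theta)$. Let $f_1=f_0+\frac n2\log(1+z_0)$. For $\mathbf M\in\mathbb R^n$, let $\mathbb G_{\mathbf M}$ be the Gaussian measure with mean $\mathbf M$ and inverse covariance $-(1+z_0)\Delta+P_0$.

We use $\mathbb G_{\mathbf M}$ as a trial measure in the Gibbs variational principle. For $|\mathbf M|^2\le4\theta$, a range which contains the minimisers of $v$, this gives

$$-p(g,\nu,0)\le f_1+v(\mathbf M)+Ca_0\theta^2.\tag{A.1}$$

For the reverse bound, let $h>0$ be a point of differentiability, with $\mu_N,M,\rho$ as in Section 6.1. By (5.1) and (6.1), $\mu_N(|\varphi_0-Me_1|^2)\le C$ for large $N$. In particular,

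$$|\rho-\tfrac12M^2|\le C.\tag{A.2}$$

The relative entropy of $\mu_N$ with respect to $\mathbb G_{Me_1}$ is non-negative. With (6.1), this gives $\mathcal F_{g,\nu}(\mu_N)\ge f_1+\mu_N(v(\varphi_0))+o(1)$. The function $v+3a_0\theta^2\tau$ is convex on $\mathbb R^n$, so Jensen's inequality and (6.2) give

$$-p(g,\nu,h)+hM\ge f_1+v(Me_1)-Ca_0\theta^2.\tag{A.3}$$

We let $h\downarrow0$ as in Lemma 6.1. Then (A.1) and (A.3) give the first hypothesis of Lemma 2.2, and (A.2) gives the second, with $r(y)=\rho/\theta$. ∎
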